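\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\io}{\iota}
\newcommand{\om}{\omega}
\newcommand{\vfi}{\varphi}
\newcommand{\de}{\Delta}
\newcommand{\la}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\nab}{\nabla}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Nfi}{\mathcal{N}_\vfi}
\newcommand{\Mfi}{\mathcal{M}_\vfi}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ut}{\tilde{U}}
\newcommand{\JJ}{\mathbf{J}}

\newenvironment{demo}{\par\medskip\noindent\textbf{Proof :}\ \ }{\hfill\rule{2mm}{2mm}\par\bigskip}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
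\newtheorem{theorem}[definition]{Theorem}
\newtheorem{notation}[definition]{Notation}
\newtheorem{result}[definition]{Result}

\begin{document}

\begin{center}
{\LARGE\bf Locally compact quantum groups\\[1ex] from a single Haar weight}

\bigskip\bigskip

{\bf Claude. Autonomous unpublished manuscript}
\end{center}

\bigskip

\begin{abstract}
\noindent We characterize locally compact quantum groups by means of the left Haar weight alone. Let $(M,\de)$ be a von Neumann bialgebra with a left invariant n.s.f.\ weight whose modular group satisfies $\de\si_t=(\tau_t\ot\si_t)\de$ for some automorphisms $\tau_t$. We prove that the fundamental isometry is unitary. If the only left invariant elements of $M$ are the scalars, we construct a unitary antipode and a right Haar weight. Both hypotheses are necessary, and the first one is void for traces. In particular, every ergodic von Neumann bialgebra with a left invariant trace is a Kac algebra.
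\end{abstract}

\bigskip

\section*{Introduction}

A. Weil showed in \cite{Weil} that a measurable group with a left invariant measure is essentially a locally compact group. Only one invariant measure appears in this theorem, because the inverse turns it into a right invariant one. For quantum groups the inverse is the hardest part of the structure to obtain, and the existing definitions deal with this in one of two ways.

\medskip

The first way is to postulate the inverse. The Kac algebras of Vainerman \& Kac \cite{VK} and Enock \& Schwartz \cite{ES} have one Haar weight, together with a coinvolution and a strong invariance axiom connecting the two. The frameworks of Masuda \& Nakagami \cite{MN} and of Masuda, Nakagami \& Woronowicz \cite{MNW} follow the same pattern, with a unitary antipode and a scaling group in place of the coinvolution.

\smallskip

The second way is due to Kustermans \& Vaes (\cite{KV1}, \cite{KV2}, see also \cite{VD1}). They assume a left and a right Haar weight and construct the antipode. The right Haar weight enters at the very first step. Left invariance produces an isometry, the analogue of the shear $(x,y)\mapsto(x,xy)$, and right invariance is used to show that this isometry is surjective. It is used again to show that the antipode is well defined. We refer to \cite{VD2} for a survey of these developments.

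\medskip

This leaves the question whether one Haar weight is enough when no antipode is given. In finite dimensions, the theorem of Larson \& Sweedler \cite{LS} gives a positive answer in the presence of a counit. Its extension to multiplier Hopf algebras by Van Daele \& Wang \cite{VDW} uses a left and a right integral. The classical counterpart is the study of semigroups with an invariant measure, under hypotheses on the shear or on the topology (\cite{GK}, \cite{Arg}, \cite{MT}). To our knowledge, no operator algebraic answer has been given, not even when the weight is a trace.

\medskip

We answer the question completely for traces: a von Neumann bialgebra with a left invariant trace is a Kac algebra if and only if it is \emph{ergodic}, i.e.\ $\de(x)=1\ot x$ only for scalar $x$. For an arbitrary left invariant weight with modular group $\si$, we prove that the bialgebra is a locally compact quantum group if and only if it is ergodic and there are automorphisms $\tau_t$ such that
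$$\de\,\si_t=(\tau_t\ot\si_t)\de\qquad(t\in\R)\ .$$
This gives a description of all locally compact quantum groups which involves no right Haar weight, no antipode, no counit and no cancellation law. One point is left open: we do not know whether the displayed relation is automatic for weights that are not traces.

\smallskip

The main new step is the proof that the fundamental isometry is unitary. By analytic continuation we find a second pentagon equation, which links the isometry to its modular conjugate. This equation gives two opposite inequalities between operators that act on different legs of a tensor product. These operators then cannot depend on those legs at all, and surjectivity follows.

\medskip

Section 1 contains the statement of the main theorem, and section 2 the consequences of left invariance alone. The second pentagon equation is derived in section 3 and unitarity in section 4. We construct the unitary antipode in section 5 and the right Haar weight in section 6. Section 7 treats traces, measurable semigroups and C$^*$-algebras with a weight that need not be faithful.

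\bigskip

\section*{Notations and conventions}

Inner products are linear in the first variable and $\om_{\xi,\eta}(x)=\langle x\xi,\eta\rangle$. For a functional $\om$ we put $\overline{\om}(x)=\overline{\om(x^*)}$. The symbol $\ot$ denotes the tensor product of Hilbert spaces or of von Neumann algebras, and $\ot_{\min}$ the minimal C$^*$-tensor product. We write $\io$ for the identity map, $\chi$ for the flip of algebras and $\Sigma$ for the flip of Hilbert spaces. The norm closed linear span of a set $X$ is $[X]$. We use the leg numbering notation, so that $X_{21}=\Sigma X\Sigma$. No separability assumptions are made.

\medskip

Let $P,Q$ be von Neumann algebras and $P_0\subseteq P$ a von Neumann subalgebra. By the commutation theorem, $X\in P\ot Q$ belongs to $P_0\ot Q$ as soon as $(\io\ot\om)(X)\in P_0$ for all $\om\in Q_*$.

\medskip

Let $\vfi$ be a normal semi-finite faithful (n.s.f.) weight on a von Neumann algebra $M$. We put $\Mfi^+=\{x\in M^+\mid\vfi(x)<\infty\}$ and $\Nfi=\{x\in M\mid x^*x\in\Mfi^+\}$. We let $M$ act on the GNS-space $H$ of $\vfi$ and denote the GNS-map by $\la$. The following facts can be found in \cite{Tak}.
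\begin{itemize}
\item Every element of $M_*$ is of the form $\om_{\xi,\eta}$, with $\xi=\eta$ if it is positive. The graph of $\la$ is closed for the $\si$-weak topology on $M$ and the weak topology on $H$.
\item The closure $T$ of $\la(x)\mapsto\la(x^*)$ is involutive and has a polar decomposition $T=J\nab^{1/2}$. We have $T^*=J\nab^{-1/2}$ and $JMJ=M'$. The modular group $\si$ satisfies $\la(\si_t(x))=\nab^{it}\la(x)$.
\item A vector $\eta\in H$ is called right bounded if there is an operator $r(\eta)\in M'$ such that $r(\eta)\la(x)=x\eta$ for all $x\in\Nfi$. Such vectors are dense in $H$, and the operators $r(\eta)$ have no common kernel.
\item (Takesaki's theorem) Let $M_1\subseteq M$ be a $\si$-invariant von Neumann subalgebra on which $\vfi$ is semi-finite. Then there is a $\vfi$-preserving normal conditional expectation $E:M\to M_1$. For $x\in\Nfi$, the vector $\la(E(x))$ is the projection of $\la(x)$ on $[\la(\Nfi\cap M_1)]$.
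\end{itemize}

\bigskip

\section{Bialgebras with a left Haar weight}

A \emph{von Neumann bialgebra} is a non-zero von Neumann algebra $M$ with a unital normal $^*$-homomorphism $\de:M\to M\ot M$ such that $(\de\ot\io)\de=(\io\ot\de)\de$. A \emph{left Haar weight} is an n.s.f.\ weight $\vfi$ on $M$ such that
$$\vfi\bigl((\om\ot\io)\de(x)\bigr)=\om(1)\,\vfi(x)\qquad\text{for all }\om\in M_*^+,\ x\in\Mfi^+\ .$$
A \emph{right Haar weight} is a left Haar weight for $(M,\chi\de)$. Following definition 1.1 of \cite{KV2}, we call $(M,\de)$ a \emph{locally compact quantum group} if it has both.

\begin{definition}
Consider a von Neumann bialgebra $(M,\de)$ and a left Haar weight $\vfi$ with modular group $\si$.
\begin{enumerate}
\item We call $(M,\de)$ ergodic if the von Neumann algebra $N=\{x\in M\mid\de(x)=1\ot x\}$ equals $\C1$.
\item We call $\vfi$ compatible if for every $t\in\R$ there is a $^*$-automorphism $\tau_t$ of $M$ such that $\de\si_t=(\tau_t\ot\si_t)\de$.
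\end{enumerate}
\end{definition}

Neither continuity nor a group law is required of $t\mapsto\tau_t$. A left Haar weight which is a trace is compatible, with $\tau_t=\io$. The left Haar weight of a locally compact quantum group is compatible, with $\tau$ the scaling group (section 1 of \cite{KV2}).

\begin{theorem}\label{main}
Consider a von Neumann bialgebra $(M,\de)$ with a compatible left Haar weight. Then the following statements are equivalent.
\begin{enumerate}
\item $(M,\de)$ is a locally compact quantum group.
\item $(M,\de)$ is ergodic.
\item The elements $(\io\ot\om)\de(x)$, with $x\in M$ and $\om\in M_*$, span a $\si$-weakly dense subspace of $M$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
Ergodicity is not automatic. Let $G$ be a locally compact group and give $G\times\{0,1\}$ the product $(g,i)(h,k)=(gh,k)$. The product of the left Haar measure and the counting measure is left invariant, but every function of the second coordinate belongs to $N$.
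\end{remark}

In sections 2 to 6 we fix a von Neumann bialgebra $(M,\de)$, a compatible left Haar weight $\vfi$ and automorphisms $\tau_t$ as above. Ergodicity is not assumed.

\bigskip

\section{The fundamental isometry}

The constructions in this section are standard (see \cite{BS}, \cite{KV2}). We include the proofs in order to make sure that neither a right Haar weight nor surjectivity is used.

\medskip

For $\om\in M_*$ we define the left translation $L_\om=(\om\ot\io)\de:M\to M$.

\begin{result}\label{iso}
We have $L_\om(\Nfi)\subseteq\Nfi$ for all $\om\in M_*$. There is a unique isometry $U\in M\ot B(H)$ such that
$$(\om\ot\io)(U)\,\la(x)=\la(L_\om(x))\qquad\text{for all }\om\in M_*,\ x\in\Nfi\ .$$
If $\xi\in H$, $x\in\Nfi$ and $\eta$ is right bounded, then
\begin{equation}\label{rb}
(1\ot r(\eta))\,U(\xi\ot\la(x))=\de(x)(\xi\ot\eta)\ .
\end{equation}
\end{result}
\begin{demo}
Let $(e_i)$ be any orthonormal basis of $H$. For $\xi\in H$ and $x\in M$ we have
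\begin{equation}\label{sum}
L_{\om_{\xi,\xi}}(x^*x)=\sum_i L_{\om_{\xi,e_i}}(x)^*\,L_{\om_{\xi,e_i}}(x)\ .
\end{equation}
Take $x\in\Nfi$ and apply $\vfi$. By normality and left invariance, every $L_{\om_{\xi,e_i}}(x)$ belongs to $\Nfi$, and the vector
$$U(\xi\ot\la(x)):=\sum_i e_i\ot\la\bigl(L_{\om_{\xi,e_i}}(x)\bigr)$$
has norm $\|\xi\|\,\|\la(x)\|$. Since the basis is arbitrary, $L_{\om_{\xi,\eta}}(x)\in\Nfi$ and $\|\la(L_{\om_{\xi,\eta}}(x))\|\leq\|\xi\|\,\|\eta\|\,\|\la(x)\|$ for all $\eta\in H$.

Polarization in $\xi$ and in $x$ shows that $U$ extends to an isometry of $H\ot H$, and it has the required slices. These slices depend only on the restriction of the functional to $M$, so $U\in M\ot B(H)$. Applying $1\ot r(\eta)$ to the formula for $U$ gives (\ref{rb}).
\end{demo}

\begin{result}\label{basic}
The following properties hold.
\begin{enumerate}
\item $\de(y)\,U=U(1\ot y)$ for all $y\in M$.
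\item $(\de\ot\io)(U)=U_{23}U_{13}$.
\item $U_{12}U_{23}=U_{23}U_{13}U_{12}$.
\item If $d\in B(H)\ot M\ot B(H)$ is positive and $U_{12}^*\,d\,U_{12}=0$, then $d=0$.
\end{enumerate}
\end{result}
\begin{demo}
1. Apply both sides to $\xi\ot\la(x)$ and multiply by $1\ot r(\eta)$, which commutes with $\de(y)$. By (\ref{rb}), the outcome is $\de(yx)(\xi\ot\eta)$ in both cases. The operators $r(\eta)$ have no common kernel, so the two sides agree.

2. Coassociativity gives $L_{(\om\ot\om')\de}=L_{\om'}L_\om$.

3. By 1., we have $(\de\ot\io)(U)\,U_{12}=U_{12}U_{23}$. Now use 2.

4. The operator $d$ vanishes on the range of $U_{12}$ and commutes with $1\ot M'\ot1$. By (\ref{rb}), it vanishes on all vectors $\de(x)(\xi\ot\eta)\ot\zeta$ with $x\in\Nfi$ and $\eta$ right bounded. Let $x$ run through a bounded net that converges strongly to $1$.
\end{demo}

\begin{notation}
For $\om\in M_*$ and $\xi,\eta\in H$ we put
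$$\ell(\om)=(\om\ot\io)(U)\in B(H)\ ,\qquad u_{\xi,\eta}=(\io\ot\om_{\xi,\eta})(U)\in M\ .$$
We define $\cS$ to be the $\si$-weak closure of $\ell(M_*)$, and $M_0$ to be the $\si$-weakly closed linear span of the elements $u_{\xi,\eta}$.
\end{notation}

So $\om(u_{\xi,\eta})=\langle\ell(\om)\xi,\eta\rangle$. If $x\in\Nfi$, $\eta$ is right bounded and $\zeta\in H$, then (\ref{rb}) gives
\begin{equation}\label{coef}
u_{\la(x),\,r(\eta)^*\zeta}=(\io\ot\om_{\eta,\zeta})\de(x)\ .
\end{equation}

\begin{result}\label{mzero}
The space $M_0$ is the $\si$-weakly closed linear span of $\{(\io\ot\om)\de(x)\mid x\in M,\ \om\in M_*\}$. It is a von Neumann subalgebra of $M$, and
$$U\in M_0\ot B(H)\ ,\qquad\de(M)\subseteq M_0\ot M\ ,\qquad\de(M_0)\subseteq M_0\ot M_0\ .$$
\end{result}
\begin{demo}
The vectors $r(\eta)^*\zeta$ are total in $H$, so the first statement follows from (\ref{coef}). Hence $M_0$ is self-adjoint and contains $1$. Slicing the last two legs of $U_{13}U_{12}=U_{23}^*U_{12}U_{23}$ shows that $M_0$ is an algebra. The first two displayed relations follow by slicing, and the third one follows from result \ref{basic}.2.
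\end{demo}

\bigskip

\section{A second pentagon equation}

The adjoint of a coefficient $u_{\xi,\eta}$ is expressed through the unbounded operator $T$. Compatibility allows us to replace $T$ by $J$, at the price of replacing the adjoint by another antimultiplicative operation.

\medskip

Let $\cF$ be the Banach algebra of bounded norm continuous functions from the strip $\{z\in\C\mid0\leq\mathrm{Im}\,z\leq\frac12\}$ to $M$ that are analytic in the interior. Such a function is determined by its values on $\R$.

\begin{notation}
We define $\cD$ to be the set of $x\in M$ for which there is $f\in\cF$ with $f(t)=\tau_t(x)$ for all $t\in\R$. For such $x$ we put $x^\flat=f(\frac i2)^*$.
\end{notation}

Since every $\tau_t$ is a homomorphism, $\cD$ is an algebra, the map $x\mapsto x^\flat$ is antilinear, and $(xy)^\flat=y^\flat x^\flat$.

For $\mu\in B(H)_*$ we define $\mu^J\in B(H)_*$ by $\mu^J(y)=\overline{\mu(JyJ)}$. Thus $\om_{\xi,\eta}^J=\om_{J\xi,J\eta}$.

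\begin{lemma}\label{flat}
Consider $\mu\in B(H)_*$. Then $(\io\ot\mu)(U)\in\cD$ and $(\io\ot\mu)(U)^\flat=(\io\ot\mu^J)(U)$.
\end{lemma}
\begin{demo}
Let $\om\in M_*$. From $L_\om(x)^*=L_{\overline{\om}}(x^*)$ and the closedness of $T$, we get $\ell(\overline{\om})\,T\subseteq T\,\ell(\om)$. So for $\xi\in D(T)$ and $\eta\in D(T^*)$,
$$\om(u_{\xi,\eta}^*)=\langle\eta,\ell(\overline{\om})\xi\rangle=\langle\eta,T\ell(\om)T\xi\rangle=\langle\ell(\om)T\xi,T^*\eta\rangle\ .$$
This means that
\begin{equation}\label{adj}
u_{\xi,\eta}^*=u_{J\nab^{1/2}\xi,\,J\nab^{-1/2}\eta}\ .
\end{equation}
Compatibility gives
\begin{equation}\label{comm}
L_\om\,\si_t=\si_t\,L_{\om\tau_t}\ .
\end{equation}
Hence $\ell(\om\tau_t)=\nab^{-it}\ell(\om)\nab^{it}$, and therefore $\tau_t(u_{\xi,\eta})=u_{\nab^{it}\xi,\nab^{it}\eta}$.

\smallskip

Suppose first that $\xi$ and $\eta$ lie in a spectral subspace of $\nab$ for a compact subset of $(0,\infty)$. Put $f_{\xi,\eta}(z)=u_{\nab^{iz}\xi,\,\nab^{i\bar z}\eta}$. Because $u_{\xi,\eta}$ is antilinear in $\eta$, this function is analytic, and it belongs to $\cF$. By the formulas above, we have for $t\in\R$ that
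\begin{equation}\label{bdry}
f_{\xi,\eta}(t)=\tau_t(u_{\xi,\eta})\ ,\qquad f_{\xi,\eta}(t+\tfrac i2)^*=u_{J\nab^{it}\xi,\,J\nab^{it}\eta}\ .
\end{equation}
The three lines theorem gives $\|f_{\xi,\eta}\|\leq\|\xi\|\,\|\eta\|$. So $(\xi,\eta)\mapsto f_{\xi,\eta}$ extends to a contractive sesquilinear map from $H\times H$ to $\cF$, and (\ref{bdry}) remains true.

Now write $\mu=\sum_n\om_{\xi_n,\eta_n}$ with $\sum_n\|\xi_n\|\,\|\eta_n\|<\infty$, and use the function $\sum_nf_{\xi_n,\eta_n}\in\cF$.
\end{demo}

\begin{notation}
We put $\JJ=J\ot J$ and $\Ut=\JJ\,U\JJ$. So $\Ut$ is an isometry in $M'\ot B(H)$.
\end{notation}

\begin{corollary}\label{slices}
We have $(\om\ot\io)(\Ut)\in\cS$ for all $\om\in B(H)_*$.
\end{corollary}
\begin{demo}
A functional $\mu\in B(H)_*$ vanishes on $\cS$ if and only if $(\io\ot\mu)(U)=0$. By lemma \ref{flat}, $\mu^J$ then vanishes on $\cS$ as well. The Hahn--Banach theorem gives $J\cS J\subseteq\cS$. It remains to note that $(\om_{\xi,\eta}\ot\io)(\Ut)=J\,\ell(\om_{J\xi,J\eta})\,J$.
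\end{demo}

For a locally compact quantum group, the next equations are familiar consequences of the existence of the unitary antipode (compare the Kac systems of \cite{BS}). Here we obtain them before we know that $U$ is surjective.

\begin{proposition}\label{pent}
The following identities hold:
\begin{align}
U_{12}\,\Ut_{23}&=\Ut_{23}\,U_{12}\,U_{13}\ ,\label{p1}\\
\Ut_{12}\,U_{23}&=U_{23}\,\Ut_{12}\,\Ut_{13}\ .\label{p2}
\end{align}
\end{proposition}
\begin{demo}
Take $\xi=\xi_1\ot\xi_2$ and $\eta=\eta_1\ot\eta_2$ in $H\ot H$. Define $\mu\in B(H)_*$ by $\mu(y)=\langle(y\ot1)U\xi,U\eta\rangle$. Then
$$\mu^J(y)=\langle(y\ot1)\JJ U\xi,\JJ U\eta\rangle=\langle(y\ot1)\Ut\JJ\xi,\Ut\JJ\eta\rangle\ .$$
By result \ref{basic}.3,
$$u_{\xi_2,\eta_2}\,u_{\xi_1,\eta_1}=(\io\ot\om_{\xi,\eta})(U_{13}U_{12})=(\io\ot\om_{\xi,\eta})(U_{23}^*U_{12}U_{23})=(\io\ot\mu)(U)\ .$$
Apply $\flat$ to the outer terms. By lemma \ref{flat} we get
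$$u_{J\xi_1,J\eta_1}\,u_{J\xi_2,J\eta_2}=(\io\ot\mu^J)(U)=(\io\ot\om_{\JJ\xi,\JJ\eta})(\Ut_{23}^*U_{12}\Ut_{23})\ .$$
The left hand side equals $(\io\ot\om_{\JJ\xi,\JJ\eta})(U_{12}U_{13})$. Hence
$$\Ut_{23}^*\,U_{12}\,\Ut_{23}=U_{12}\,U_{13}\ .$$
The right hand side is an isometry, so $\Ut_{23}^*$ is isometric on the range of $U_{12}\Ut_{23}$. This range is therefore contained in the range of $\Ut_{23}$, and multiplying by $\Ut_{23}$ on the left gives (\ref{p1}). Conjugating (\ref{p1}) by $J\ot J\ot J$ gives (\ref{p2}).
\end{demo}

\bigskip

\section{The fundamental isometry is unitary}

The next lemma is the heart of the paper. In the commutative case, $U$ is the family of Koopman isometries $U_x$ of the left translations. The lemma then says that the distance from $U_x\xi$ to an invariant subspace does not depend on $x$.

\begin{lemma}\label{const}
Consider a Hilbert space $K$ and a projection $q$ on $H\ot K$ whose kernel is invariant under $\cS\ot1$. Then there is an operator $g$ on $H\ot K$ such that $0\leq g\leq q$ and
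$$U_{12}^*\,q_{23}\,U_{12}=\Ut_{12}^*\,q_{23}\,\Ut_{12}=g_{23}\ .$$
\end{lemma}
\begin{demo}
In this proof we treat $K'=H\ot K$ as a single leg. Put $X=U\ot1$ and $\tilde X=\Ut\ot1$, considered as isometries of $H\ot K'$. Define
$$F=X^*(1\ot q)X\ ,\qquad\tilde F=\tilde X^*(1\ot q)\tilde X\ .$$
By assumption and by corollary \ref{slices}, both $X$ and $\tilde X$ leave $H\ot\ker q$ invariant. So $F$ and $\tilde F$ are positive contractions that vanish on $H\ot\ker q$. Hence
\begin{equation}\label{leq}
F\leq1\ot q\ ,\qquad\tilde F\leq1\ot q\ .
\end{equation}

On $H\ot H\ot K'$, equation (\ref{p2}) reads $\Ut_{12}X_{23}=X_{23}\Ut_{12}\tilde X_{13}$. Call this operator $Y$ and compute $Y^*q_3Y$ from both expressions. Since the isometry $\Ut_{12}$ commutes with $q_3$, we find with (\ref{leq}) that
$$F_{23}=\tilde X_{13}^*\,\Ut_{12}^*\,F_{23}\,\Ut_{12}\,\tilde X_{13}\ \leq\ \tilde X_{13}^*\,\Ut_{12}^*\,q_3\,\Ut_{12}\,\tilde X_{13}=\tilde F_{13}\ .$$
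Equation (\ref{p1}) reads $U_{12}\tilde X_{23}=\tilde X_{23}U_{12}X_{13}$, and the same computation gives $\tilde F_{23}\leq F_{13}$. Interchanging the first two legs turns this into $\tilde F_{13}\leq F_{23}$.

\smallskip

We conclude that $F_{23}=\tilde F_{13}$. Slicing the first leg with a normal state shows that $F=1\ot g$ for some positive operator $g$ on $K'$. Then also $\tilde F=1\ot g$, and $g\leq q$ by (\ref{leq}).
\end{demo}

\begin{theorem}\label{unitary}
The isometry $U$ is unitary.
\end{theorem}
\begin{demo}
Put $p=UU^*\in M\ot B(H)$ and $q=1-p$. By result \ref{basic}.3, $U_{12}$ maps the range of $U_{23}$ into itself. So $\ker q=U(H\ot H)$ is invariant under $\cS\ot1$. Let $g$ be the operator given by lemma \ref{const}, with $K=H$.

\smallskip

We first show that $g\in M\ot B(H)$. Let $x\in M$. By result \ref{basic}.1, applied to $x$ and to $x^*$, we have
$$\Ut(1\ot JxJ)=\JJ\de(x)\JJ\,\Ut\ ,\qquad(1\ot JxJ)\Ut^*=\Ut^*\,\JJ\de(x)\JJ\ .$$
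The operator $\JJ\de(x)\JJ\ot1$ belongs to $M'\ot M'\ot1$, so it commutes with $q_{23}$. Hence $g_{23}=\Ut_{12}^*q_{23}\Ut_{12}$ commutes with $1\ot JxJ\ot1$, as required.

\smallskip

Next we show that $g=q$. Apply $\de$ to the first leg of the equality $U_{12}^*q_{23}U_{12}=g_{23}$. By result \ref{basic}.2,
$$g_{34}=U_{13}^*\,(U_{23}^*\,q_{34}\,U_{23})\,U_{13}=U_{13}^*\,g_{34}\,U_{13}\ .$$
So $U_{12}^*(q-g)_{23}U_{12}=0$. Because $q-g$ is a positive element of $M\ot B(H)$, result \ref{basic}.4 gives $g=q$. Consequently,
$$U_{12}^*\,p_{23}\,U_{12}=p_{23}\ .$$

By result \ref{basic}.1, we also have $U_{12}^*\,(\de\ot\io)(p)\,U_{12}=p_{23}$. The difference
$$d=p_{23}-(\de\ot\io)(p)=U_{23}\,q_{13}\,U_{23}^*$$
is therefore a positive element of $M\ot M\ot B(H)$ with $U_{12}^*\,d\,U_{12}=0$. Using result \ref{basic}.4 again, we get $d=0$. Thus $q_{13}=U_{23}^*\,d\,U_{23}=0$.
\end{demo}

So $W=U^*$ is a multiplicative unitary and $\de(x)=W^*(1\ot x)W$ for all $x\in M$.

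\bigskip

\section{The unitary antipode}

Now that $U$ and $\Ut$ are unitary, proposition \ref{pent} becomes a form of Fell's absorption principle \cite{Fell}. It says that the product $U_{23}\Ut_{13}^*$ is equivalent both to a multiple of $U$ and to a multiple of $\Ut^*$. Comparing two objects that absorb on opposite sides is the classical way to show that a measure class on a group is invariant under inversion (see \cite{Mac}). We use it here to construct the inversion.

\begin{lemma}\label{absorb}
The unitary $Z=U_{21}\Ut^*$ on $H\ot H$ satisfies $Z_{12}\,U_{23}\,Z_{12}^*=\Ut_{13}^*$.
\end{lemma}
\begin{demo}
Equations (\ref{p2}) and (\ref{p1}) can be rewritten as
$$U_{23}\,\Ut_{13}^*=\Ut_{12}^*\,U_{23}\,\Ut_{12}\qquad\text{and}\qquad U_{13}\,\Ut_{23}^*=U_{12}^*\,\Ut_{23}^*\,U_{12}\ .$$
Interchange the first two legs in the second equation and compare with the first one. This gives $\Ut_{12}^*U_{23}\Ut_{12}=U_{21}^*\Ut_{13}^*U_{21}$.
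\end{demo}

Let $j$ denote the $^*$-antiautomorphism of $B(H)$ given by $j(y)=Jy^*J$. Then $\om_{\xi,\eta}\,j=\om_{J\eta,J\xi}$ and $\Ut^*=(j\ot j)(U)$.

\begin{proposition}\label{antipode}
There is a unique $^*$-antiautomorphism $R$ of $M_0$ such that $R(u_{\xi,\eta})=u_{J\eta,J\xi}$ for all $\xi,\eta\in H$. It satisfies
$$R^2=\io\ ,\qquad(R\ot j)(U)=U\ ,\qquad\chi(R\ot R)\de=\de R\ \text{ on }M_0\ .$$
\end{proposition}
\begin{demo}
Slice the third leg in lemma \ref{absorb} with $\om_{\xi,\eta}$. This gives
$$Z(1\ot u_{\xi,\eta})Z^*=j(u_{J\eta,J\xi})\ot1\ .$$
Taking $\si$-weakly closed linear spans, we see that $Z(1\ot M_0)Z^*=j(M_0)\ot1$. So the formula $Z(1\ot x)Z^*=j(R(x))\ot1$ defines a $^*$-antiautomorphism $R$ of $M_0$ with the required values. Uniqueness and the first two identities follow from these values and normality.

By result \ref{basic}.2, and because $R\ot R\ot j$ reverses products,
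$$\bigl(\chi(R\ot R)\de\ot j\bigr)(U)=(\chi\ot\io)(U_{13}U_{23})=U_{23}U_{13}=(\de R\ot j)(U)\ .$$
Slicing the last leg gives the third identity.
\end{demo}

\bigskip

\section{The right Haar weight}

If $M_0=M$, then $\vfi R$ is a right Haar weight. It remains to connect this condition with ergodicity. The first half of the next proof is the untwisting argument of Landstad duality \cite{Lan}. The second half follows the proof of the density conditions in section 1 of \cite{KV2}, which goes back to \cite{ES}.

\begin{proposition}\label{generate}
The von Neumann algebra $M$ is generated by $M_0$ and $N$.
\end{proposition}
\begin{demo}
Put $\theta=jR$, which is a faithful normal representation of $M_0$ on $H$. Put also $V=U_{21}^*\in B(H)\ot M_0$. Result \ref{basic}.2 gives $(\io\ot\de)(V)=V_{12}V_{13}$.

Let $a\in M_0$ and apply $R\ot j$ to $\de(R(a))=U(1\ot R(a))U^*$. By proposition \ref{antipode}, we get $(\io\ot\theta)\chi\de(a)=U^*(1\ot\theta(a))U$. In other words,
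\begin{equation}\label{impl}
(\theta\ot\io)\de(a)=V(\theta(a)\ot1)V^*\ .
\end{equation}

Now take $x\in M$. Since $\de(x)\in M_0\ot M$, we can form $y=(\theta\ot\io)\de(x)\in B(H)\ot M$. Coassociativity and (\ref{impl}) give $(\io\ot\de)(y)=V_{12}\,y_{13}\,V_{12}^*$. Hence
$$(\io\ot\de)(V^*yV)=V_{13}^*\,y_{13}\,V_{13}=(V^*yV)_{13}\ ,$$
which means that $V^*yV\in B(H)\ot N$. Therefore $y\in B(H)\ot(M_0\cup N)''$. Every normal functional on $M_0$ has the form $\mu\theta$ with $\mu\in B(H)_*$. So $L_\om(x)\in(M_0\cup N)''$ for all $\om\in M_*$.

\medskip

Let $M_1$ be the von Neumann algebra generated by all the elements $L_\om(x)$. It suffices to show that $M_1=M$. By (\ref{comm}), $M_1$ is $\si$-invariant. If $\om$ is a normal state and $(x_i)$ is a net in $\Mfi^+$ increasing to $1$, then $(L_\om(x_i))$ is a net in $\Mfi^+\cap M_1$ increasing to $1$. So $\vfi$ is semi-finite on $M_1$.

The space $\la(\Nfi\cap M_1)$ contains all vectors $\ell(\om)\la(x)$. If $\eta$ is orthogonal to these vectors, then $H\ot\eta$ is orthogonal to the range of $U$, so $\eta=0$ by theorem \ref{unitary}. Takesaki's theorem now gives $\Nfi\subseteq M_1$, and thus $M_1=M$.
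\end{demo}

\noindent\textbf{Proof of theorem \ref{main} :}\ \
Every locally compact quantum group is ergodic (result 5.13 of \cite{KV1}, carried over to von Neumann algebras as in section 1 of \cite{KV2}). So 1.\ implies 2.

By result \ref{mzero}, statement 3.\ means that $M_0=M$. So 2.\ implies 3.\ by proposition \ref{generate}.

Finally assume that $M_0=M$. Then $\psi=\vfi R$ is an n.s.f.\ weight on $M$. For $\om\in M_*^+$ and $x\in\mathcal{M}_\psi^+$, proposition \ref{antipode} gives
$$\psi\bigl((\io\ot\om)\de(x)\bigr)=\vfi\bigl((\om R\ot\io)\de(R(x))\bigr)=\om(1)\,\psi(x)\ .$$
So $\psi$ is a right Haar weight, and 3.\ implies 1.\hfill\rule{2mm}{2mm}

\bigskip

\begin{corollary}
A von Neumann bialgebra is a locally compact quantum group if and only if it is ergodic and has a compatible left Haar weight.
\end{corollary}

\begin{remark}\rm
Compatibility was used twice: in lemma \ref{flat}, and for the $\si$-invariance of $M_1$. Without it we still have (\ref{adj}), but we see no way to pass from $T$ to $J$. We know of no left Haar weight that fails to be compatible, and we have not proved that none exists.
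\end{remark}

\bigskip

\section{Traces, measurable semigroups and C$^*$-algebras}

Recall from \cite{ES} that a Kac algebra is a von Neumann bialgebra with an involutive $^*$-antiautomorphism $\kappa$ and an n.s.f.\ weight $\vfi$ such that
\begin{itemize}
\item $\chi(\kappa\ot\kappa)\de=\de\kappa$, and $\kappa\si_t=\si_{-t}\kappa$ for all $t\in\R$,
\item $(\io\ot\vfi)\de(x)=\vfi(x)1$ for all $x\in M^+$,
\item $\kappa\bigl((\io\ot\vfi)(\de(a^*)(1\ot b))\bigr)=(\io\ot\vfi)((1\ot a^*)\de(b))$ for all $a,b\in\Nfi$.
\end{itemize}

\begin{corollary}\label{kac}
Consider a von Neumann bialgebra $(M,\de)$ with a left Haar weight $\vfi$ which is a trace. Then there is a map $\kappa$ making $(M,\de,\kappa,\vfi)$ into a Kac algebra if and only if $(M,\de)$ is ergodic.
\end{corollary}
\begin{demo}
A Kac algebra is a locally compact quantum group and hence ergodic. Conversely, suppose that $(M,\de)$ is ergodic. A trace is compatible, so $(M,\de)$ is a locally compact quantum group by theorem \ref{main}.

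Its scaling group satisfies $(\tau_t\ot\io)\de=\de$, and is therefore trivial by statement 3.\ of that theorem. So the antipode coincides with the unitary antipode, which we take as $\kappa$. Since $\si$ is trivial, the first axiom holds. The other two are the strengthened left invariance and the strong left invariance proved in \cite{KV2}.
\end{demo}

In the commutative case we obtain a version of Weil's theorem in which no unit, inverse or cancellation law is assumed.

\begin{corollary}
Consider a non-zero $\si$-finite measure space $(X,m)$ with a measurable product $X\times X\to X$ which is associative almost everywhere. Assume that
\begin{enumerate}
\item for every measurable set $B$, we have $m(\{y\mid xy\in B\})=m(B)$ for almost all $x$,
\item every $f\in L^\infty(X,m)$ with $f(xy)=f(y)$ almost everywhere is constant.
\end{enumerate}
Then there are a locally compact group $G$ and an isomorphism $L^\infty(X,m)\cong L^\infty(G)$ which respects the comultiplications and sends $m$ to a left Haar measure.
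\end{corollary}
\begin{demo}
By 1.\ and Fubini's theorem, $\de(f)(x,y)=f(xy)$ defines a von Neumann bialgebra, and integration against $m$ is a left Haar weight. By corollary \ref{kac} we get a commutative Kac algebra. Every commutative Kac algebra is the Kac algebra $L^\infty(G)$ of a locally compact group (chapter 4 of \cite{ES}).
\end{demo}

We end with the C$^*$-algebraic form of theorem \ref{main}, using the terminology of \cite{KV1}. In particular, KMS weights are non-zero, densely defined and lower semi-continuous, and they are extended to the multiplier algebra $M(A)$. They need not be faithful.

Let $\vfi_A$ be a KMS weight on $A$ with modular group $\si^A$ and GNS-construction $(H,\pi,\la_A)$. By section 1 of \cite{KV1}, there is an n.s.f.\ weight $\vfi$ on $\pi(A)''$ such that $\vfi\pi=\vfi_A$ and $\si_t\pi=\pi\si^A_t$. Its GNS-map $\la$ is the closure of $\pi(a)\mapsto\la_A(a)$.

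\begin{proposition}
Consider a C$^*$-algebra $A$ and a non-degenerate coassociative $^*$-homomorphism $\de_A:A\to M(A\ot_{\min}A)$ such that $[\de_A(A)(1\ot A)]=A\ot_{\min}A$. Let $\vfi_A$ be a left invariant KMS weight on $A$. Assume that for every $t\in\R$ there are a $^*$-automorphism $\tau_t$ of $A$ and a number $c_t>0$ such that
$$\de_A\si^A_t=(\tau_t\ot\si^A_t)\de_A\qquad\text{and}\qquad\vfi_A\tau_t=c_t\,\vfi_A\ .$$
(For a trace, take $\si^A_t=\tau_t=\io$.) Then $\de_A$ descends to $\pi(A)$ and makes it into a reduced C$^*$-algebraic quantum group.
\end{proposition}
\begin{demo}
Put $M=\pi(A)''$ and $\rho=(\pi\ot\pi)\de_A$. Let $\xi\in H$ and let $\eta$ be right bounded. Since $\om_{\eta,\eta}\leq\|r(\eta)\|^2\vfi$, left invariance gives
$$\|\rho(a)(\xi\ot\eta)\|\leq\|r(\eta)\|\,\|\xi\|\,\|\la_A(a)\|\qquad\text{for all }a\in\mathcal{N}_{\vfi_A}\ .$$
So $\la_A(a)\mapsto\rho(a)(\xi\ot\eta)$ extends to a bounded intertwiner from $\pi$ to $\rho$. The ranges of these intertwiners are total in $H\ot H$, so $\rho$ is contained in a multiple of $\pi$. Hence there is a normal $^*$-homomorphism $\de:M\to M\ot M$ with $\de\pi=\rho$, and $(M,\de)$ is a von Neumann bialgebra.

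\smallskip

The proof of result \ref{iso} gives an isometry $U$ such that $(\om\ot\io)(U)\la(x)=\la(L_\om(x))$ for $x\in\pi(\mathcal{N}_{\vfi_A})$. These elements form a core for the closed map $\la$, so the formula holds for all $x\in\Nfi$. By (\ref{sum}),
$$\vfi\bigl(L_{\om_{\xi,\xi}}(x^*x)\bigr)=\|U(\xi\ot\la(x))\|^2=\|\xi\|^2\,\vfi(x^*x)\ .$$
So $\vfi$ is a left Haar weight. The unitary $\la_A(a)\mapsto c_t^{-1/2}\la_A(\tau_t(a))$ implements an automorphism of $M$ that sends $\pi(a)$ to $\pi(\tau_t(a))$. Hence $\vfi$ is compatible.

\smallskip

The density assumption and (\ref{coef}) give
$$\pi(A)=[\,(\io\ot\om)\de(\pi(a))\mid a\in A,\ \om\in M_*\,]=[\,u_{\xi,\eta}\mid\xi,\eta\in H\,]\ .$$
By theorem \ref{main}, $(M,\de)$ is a locally compact quantum group. Taking adjoints, we see that $\pi(A)=[\,(\io\ot\mu)(W)\mid\mu\in B(H)_*\,]$. By section 1 of \cite{KV2}, this C$^*$-algebra with the restriction of $\de$ is a reduced C$^*$-algebraic quantum group.
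\end{demo}

\end{document}
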